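\documentclass[a4paper]{amsart}

\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\yinv}{\mathcal{Y}}
\newcommand{\dv}{d\mu}
\DeclareMathOperator{\Vol}{Vol}

\title{Yamabe Invariants and Simply Connected Symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that LeBrun's formula for the Yamabe invariant of a surface of general type fails for simply connected minimal symplectic $4$-manifolds, by using a curvature estimate that involves five solutions of the Seiberg-Witten equations at once.
  We also find arbitrarily many homeomorphic such manifolds with distinct Yamabe invariants.
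\end{abstract}
\maketitle

\section{Introduction}
  The Yamabe invariant of a minimal complex surface of general type is determined by its homotopy type.
  Half of the proof of this fact applies to symplectic $4$-manifolds without change.
  We will show that the fact itself is false for them, even when they are simply connected.

  Let us first fix the definition.
  For a closed $4$-manifold $X$ and a conformal class $C$ on it, set
  \[
    \yinv(X,C) := \inf_{g \in C} \frac{\int_X s_g \,\dv_g}{\Vol(X,g)^{1/2}}, \qquad \yinv(X) := \sup_C \yinv(X,C),
  \]
  where $s_g$ is the scalar curvature.
  The infimum is attained by a metric of constant scalar curvature.
  The number $\yinv(X)$ is the Yamabe invariant of Kobayashi \cite{Kob} and Schoen \cite{Sch}.

  LeBrun \cite{L96,L99} proved that a minimal complex surface $X$ of general type satisfies
  \begin{equation} \label{eq:lebrun}
    \yinv(X) = -4\pi\sqrt{2c_1^2(X)}.
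  \end{equation}
  By Taubes' theorem \cite{T94}, his argument gives the inequality $\le$ for minimal symplectic $4$-manifolds of general type, and this raises the question whether equality holds for them.
  \c{S}uvaina \cite{Suv} proved that it does for a class of rational blow-downs, which includes simply connected non-complex examples.
  If the fundamental group is unrestricted, there is an easy counterexample: a Kodaira fibration with the opposite orientation is symplectic \cite{Thu,L00}, and reversing the orientation lowers $c_1^2$ but does not change $\yinv$.
  No simply connected manifold is known to which this trick applies, and to our knowledge the simply connected case has remained open.

  Our main results settle it.
  Throughout, $\chi$ is the Euler characteristic, $\tau$ is the signature, and $c_1^2 = 2\chi+3\tau$.

  \begin{theorem} \label{thm:one}
    There exists a closed, simply connected, minimal symplectic $4$-manifold $Z$ with $c_1^2(Z) = 480$ and
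    \[
      \yinv(Z) < -4\pi\sqrt{2\big(c_1^2(Z)+2\big)}.
    \]
  \end{theorem}

  \begin{theorem} \label{thm:many}
    For every $m \ge 1$, there exist a simply connected minimal complex surface $M$ of general type and minimal symplectic $4$-manifolds $M_1,\dots,M_m$, all homeomorphic to $M$, such that
    \[
      \yinv(M_m) < \dots < \yinv(M_1) < \yinv(M) = -4\pi\sqrt{2c_1^2(M)}.
    \]
  \end{theorem}

  Homeomorphic manifolds with many different negative Yamabe invariants were known from blow-ups and connected sums \cite{L96,IL}.
  The manifolds in Theorem \ref{thm:many} are irreducible, by \cite{Kot}.
  We estimate their Yamabe invariants from both sides, but we do not determine the exact values.

  The proofs rest on Proposition \ref{prop:estimate} and Proposition \ref{prop:Z}.
  The first says that if LeBrun's estimate is nearly sharp for five monopole classes, then the square of their sum cannot be much smaller than the square of each.
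  The reason is that the five self-dual curvature forms must nearly agree up to sign at most points, and five signs cannot add up to zero.
  The second provides a simply connected manifold with five symplectic forms whose canonical classes add up to a class of square zero.
  These forms come from the five conic fibrations of the del Pezzo surface of degree five.

\section{The Seiberg-Witten equations and a curvature estimate}

\subsection{The Seiberg-Witten equations}
  We use the conventions of \cite{L96,L01}.
  Let $X$ be a closed, oriented, connected $4$-manifold with $b_+(X) \ge 2$.
  A class $a \in H^2(X;\R)$ is a monopole class if it is the first Chern class of a $\mathrm{Spin}^c$-structure for which the equations
  \[
    D_A\Phi = 0, \qquad F_A^+ = \sqrt{-1}\,\sigma(\Phi)
  \]
  have a solution for every Riemannian metric.
  The canonical class of a symplectic form inducing the orientation is a monopole class \cite{T94}.

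  Every solution satisfies
  \begin{equation} \label{eq:weitz}
    0 = 2d^*d|\Phi|^2 + 4|\nabla_A\Phi|^2 + s|\Phi|^2 + |\Phi|^4.
  \end{equation}
  The real closed form $\gamma := -2\sqrt{2}\sqrt{-1}\,F_A$ represents $-4\sqrt{2}\pi a$.
  Its self-dual part $\psi := \gamma^+$ is the image of $\Phi$ under the Hopf map, so that
  \begin{equation} \label{eq:hopf}
    |\psi| = |\Phi|^2, \qquad |\nabla\psi| \le 2|\Phi||\nabla_A\Phi|.
  \end{equation}

\subsection{An estimate for five monopole classes}
  Several monopole classes were used together in \cite{IL,L09}, where one selects the best class for each metric.
  We will instead compare the solutions with one another pointwise.
  Applying the Weitzenb\"ock formula for self-dual forms to $\psi$ is an idea of LeBrun \cite{L01}.

  \begin{proposition} \label{prop:estimate}
    Let $X$ be a closed, oriented, connected $4$-manifold with $b_+(X) \ge 2$.
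    Let $a_0,\dots,a_4$ be monopole classes with the same square $q > 0$.
    Then $\yinv(X) < 0$ and
    \[
      \frac{\yinv(X)^2}{32\pi^2} \ge q + \frac{q - (a_0+\dots+a_4)^2}{200}.
    \]
  \end{proposition}

  \begin{proof}
    Fix a conformal class $C$, a Yamabe metric in it, and a solution $(A_i,\Phi_i)$ for each $a_i$.
    If $s \ge 0$, then (\ref{eq:weitz}) gives $\Phi_i = 0$, and hence $q \le 0$.
    Thus we may normalise the metric by $s = -1$, and then $\yinv(X,C) = -\Vol(X)^{1/2}$.
    By the maximum principle, $|\psi_i| \le 1$.
    Set $E := \Vol(X) - 32\pi^2q$.
    For each $i$, we have
    \begin{equation} \label{eq:E}
      E = \int_X (1-|\psi_i|^2)\,\dv + \int_X |\gamma_i^-|^2\,\dv,
    \end{equation}
    and both terms are non-negative.
    By (\ref{eq:weitz}), (\ref{eq:hopf}), and the inequality $2t(1-t) \le 1-t^2$,
    \begin{equation} \label{eq:grad}
      \int_X |\nabla\psi_i|^2\,\dv \le 4\int_X |\nabla_{A_i}\Phi_i|^2\,\dv = \int_X |\psi_i|(1-|\psi_i|)\,\dv \le \frac{E}{2}.
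    \end{equation}

    We next estimate the cross products of the $\psi_i$ in the oriented rank $3$ bundle $\Lambda^+$.
    On self-dual forms, $(d+d^*)^2 = \nabla^*\nabla + \mathcal{R}$, where $\mathcal{R} = s/3 - 2W^+$ has trace $s = -1$.
    Since $0 \le |(d+d^*)\alpha|^2 \le 4|\nabla\alpha|^2$, any two self-dual forms satisfy
    \begin{equation} \label{eq:R}
      \left| \int_X \langle \mathcal{R}\alpha, \alpha' \rangle\,\dv \right| \le 3\int_X |\nabla\alpha||\nabla\alpha'|\,\dv.
    \end{equation}
    Set $x := \psi_0$, $y := \psi_i$, and $z := x \times y$.
    Cramer's rule gives
    \[
      x \otimes (y \times z) + y \otimes (z \times x) + z \otimes z = |z|^2\,\mathrm{Id},
    \]
    and therefore
    \[
      -|z|^2 = \langle \mathcal{R}x, y \times z \rangle + \langle \mathcal{R}y, z \times x \rangle + \langle \mathcal{R}z, z \rangle.
    \]
    Write $v := |\nabla x|$ and $w := |\nabla y|$.
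    As $|x|,|y| \le 1$, the covariant derivatives of $y \times z$, $z \times x$, and $z$ are bounded by $v+2w$, $2v+w$, and $v+w$ respectively.
    Moreover,
    \[
      v(v+2w) + w(2v+w) + (v+w)^2 \le 5(v^2+w^2).
    \]
    Thus (\ref{eq:grad}) and (\ref{eq:R}) yield
    \begin{equation} \label{eq:cross}
      \int_X |\psi_0 \times \psi_i|^2\,\dv \le 15E.
    \end{equation}

    Set $t_i := \langle \psi_0,\psi_i \rangle \in [-1,1]$.
    We have
    \[
      1-|t_i| \le 1-t_i^2 \le (1-|\psi_0|^2) + (1-|\psi_i|^2) + |\psi_0 \times \psi_i|^2,
    \]
    so the integral of $1-|t_i|$ is at most $17E$ by (\ref{eq:E}) and (\ref{eq:cross}).
    A sum of five signs has absolute value at least $1$; hence,
    \[
      \Big|\sum_i \psi_i\Big| \ge \Big|\sum_i t_i\Big| \ge 1 - \sum_i (1-|t_i|).
    \]
    It follows that $|\sum_i \psi_i|^2 \ge 1 - 2\sum_i (1-|t_i|)$.
    Using (\ref{eq:E}) once more, we obtain
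    \begin{align*}
      32\pi^2 \Big(\sum_i a_i\Big)^2 &= \int_X \Big|\sum_i \psi_i\Big|^2\,\dv - \int_X \Big|\sum_i \gamma_i^-\Big|^2\,\dv \\
      &\ge \Vol(X) - 170E - 25E \ge 32\pi^2 q - 200E.
    \end{align*}
    Since $\yinv(X,C)^2 = 32\pi^2q + E$ with $E \ge 0$, and $C$ was arbitrary, the proposition follows.
  \end{proof}

\section{Del Pezzo surfaces and five symplectic forms}
  In this section we glue $120$ copies of an open del Pezzo surface, half of them with the opposite orientation, into a closed manifold with five symplectic forms.

\subsection{The del Pezzo surface of degree five}
  Let $S = \overline{M}_{0,5}$ be the blow-up of $\CP^2$ at four general points.
  We recall the following facts; see \cite[Section 8.5]{Dol}.
  \begin{itemize}
    \item $S$ contains ten lines $D_A$, indexed by the two-element subsets $A \subset \Z_5$, and they generate $H_2(S;\Z)$.
    \item Distinct lines $D_A$ and $D_B$ meet if and only if $A \cap B = \emptyset$, and then transversely in one point. There are fifteen such crossing points, three on each line, and the union $D$ of the lines is connected.
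    \item For each $j \in \Z_5$, there is a conic fibration $f_j \colon S \to \CP^1$. The line $D_A$ is a section if $j \in A$. The other six lines form the three singular fibres, each of which has one node.
    \item The anticanonical class $L$ and the fibre class $F_j$ satisfy $L \cdot D_A = 1$, $L^2 = 5$, and $L \cdot F_j = 2$.
  \end{itemize}
  Set $u(j,A) := 1$ if $j \in A$, and $u(j,A) := -1$ otherwise.
  Then
  \begin{equation} \label{eq:Lj}
    (2F_j-L) \cdot D_A = u(j,A), \qquad (2F_j-L)^2 = -3, \qquad \sum_j u(j,A) = -1.
  \end{equation}
  At each crossing point, choose holomorphic coordinates $(z,w)$ in which the two lines are the axes.
  The torus $T^2$ acts there by rotating $z$ and $w$.

  As in \cite{L00}, each fibration gives a form compatible with the opposite orientation.

  \begin{lemma} \label{lem:forms}
    After rescaling the coordinates, there exist a K\"ahler form $\Omega^+$ and closed $2$-forms $\Omega_j^-$ on $S$, for $j \in \Z_5$, with the following properties:
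    \begin{enumerate}
      \item all six forms are $T^2$-invariant near the polydiscs $\{|z|,|w| \le 2\}$;
      \item $\Omega_j^- \wedge \Omega_j^- < 0$ outside the polydiscs $\{|z|,|w| < 1\}$;
      \item $u(j,A)\,\Omega_j^-$ restricts to a positive area form on $D_A$.
    \end{enumerate}
  \end{lemma}

  \begin{proof}
    Near a crossing point, any K\"ahler form has a potential $\varphi$ comparable with $|z|^2+|w|^2$.
    Replace it by a regularised maximum of $\varphi-c'$ and $c(|z|^2+|w|^2)$, for small $c,c' > 0$.
    This gives $\Omega^+$.

    In a local coordinate on $\CP^1$ centred at a critical value, $f_j$ has the form $zh$ or $zwh$ near a crossing point, up to exchanging $z$ and $w$, where $h(0) \ne 0$.
    Consider the map
    \[
      (z,w) \mapsto \big( z + \rho\, z\,(h/h(0)-1),\, w \big),
    \]
    where $\rho$ is a standard cut-off function at a small scale.
    It preserves the lines, and tends to the identity in $C^1$ as the scale tends to zero.
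    Composing $f_j$ with the inverses of these maps, we obtain a map $f_j'$ that is a monomial near every crossing point.

    Let $\beta$ be an area form on $\CP^1$ that is rotation invariant near the critical values.
    Since taming the complex structure is an open condition, $(f_j')^*\beta \wedge \Omega^+ > 0$ away from the three nodes.
    Rescale the coordinates so that the polydiscs of radius $2$ are small, and lie in the region where $\Omega^+$ and all the $(f_j')^*\beta$ are invariant.
    Then $\Omega_j^- := C(f_j')^*\beta - \Omega^+$ has the required properties for large $C$.
  \end{proof}

\subsection{The manifold $X_0$}
  Let $V \to S$ be the real oriented blow-up along the ten lines.
  It is a compact manifold with corners, with interior $S \setminus D$ and $\chi(V) = 2$.
  Its face $Y_A$ over $D_A$ is a principal circle bundle over a pair of pants.
  Over each crossing point it has a corner torus, with a neighbourhood $T^2 \times [0,2]^2$ given by polar coordinates.

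  Let $G$ be the alternating group of the set $\Z_5$.
  Set $P := \{0,1\}$ and $Q := \{2,4\}$, and consider the $5$-cycles $r := (0\,1\,2\,3\,4)$ and $r' := (2\,0\,4\,1\,3)$.
  They generate $G$, as $r'$ is not a power of $r$.
  Every two-element subset is uniquely of the form $r^kP$ or $r^kQ$ with $k \in \Z_5$, and we define
  \[
    g_{r^kP} := r^{-k}, \qquad g_{r^kQ} := r'r^{-k}.
  \]
  These elements satisfy
  \begin{equation} \label{eq:g}
    g_A(A) = P, \quad \text{and} \quad g_Ag_B^{-1} \text{ is a $5$-cycle if } A \cap B = \emptyset.
  \end{equation}
  Indeed, if $A$ and $B$ are translates of each other, then $g_Ag_B^{-1}$ is conjugate to a non-trivial power of $r$.
  Otherwise $\{A,B\} = \{r^kP,r^kQ\}$ for some $k$, and $g_Ag_B^{-1} = (r')^{\pm1}$.

  For each $g \in G$, take a copy $V_g^+$ of $V$ with the complex orientation and a copy $V_g^-$ with the opposite one.
  We call them positive and negative tiles.
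  For all $g$ and $A$, glue the face $Y_A$ of $V_g^-$ to the face $Y_A$ of $V_{g_Ag}^+$ by the identity.
  By (\ref{eq:g}), ten tiles are arranged cyclically around each corner torus $c$, the positive ones being indexed by an orbit of $g_Ag_B^{-1}$.
  For $0 < \rho \le 2$, their subsets $T^2 \times [0,\rho]^2$ form a block
  \[
    N_c(\rho) = T^2 \times \Delta_c(\rho),
  \]
  where $\Delta_c(\rho)$ is a disc.
  We thus obtain a closed, oriented, connected $4$-manifold $X_0$ with $\chi(X_0) = 240$.
  We smooth it by using collars of the faces that extend the polar coordinates, and the conformal structure at the centre of each disc.

  \begin{lemma} \label{lem:spin}
    $X_0$ is spin.
  \end{lemma}

  \begin{proof}
    As $c_1(S)$ is an integral combination of the lines, $V$ is spin, and so is its double.
    The manifold $X_0$ covers this double, with branching of order five along the corner tori.
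    The pulled-back spin structure extends over these tori, because an odd cover of a bounding spin circle is bounding.
  \end{proof}

\subsection{Five symplectic forms}
  Let $X_0^\circ$ be the complement of the interiors of the blocks $N_c(1)$.
  The faces meet $X_0^\circ$ in disjoint hypersurfaces, which we call truncated faces.
  They have disjoint collars $Y \times [-\delta,\delta]$, where the coordinate $t \in [-\delta,\delta]$ is positive in the positive tile.

  Choose a flat connection form $\alpha_A$ on $Y_A$ that is $T^2$-invariant near the parts of $Y_A$ in the blocks $N_c(2)$.
  On the collar of a face of type $A$, set $\xi := \ker dt \cap \ker \alpha_A$, and orient this plane field by the complex orientation of $D_A$.
  The orientation of $X_0$ is then given by $dt \wedge \alpha_A$ and the orientation of $\xi$.

  For $i \in \Z_5$, we attach to the face $Y$ of type $A$ between $V_g^-$ and $V_{g_Ag}^+$ the sign
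  \begin{equation} \label{eq:sign}
    u_i(Y) := u(g(i),A) = u(g_Ag(i),P).
  \end{equation}
  Note that all faces of a positive tile have the same sign.

  By a seam we mean a properly embedded arc in the base of a truncated face $Y$ that joins two different boundary circles and is radial in the blocks $N_c(2)$.
  Its preimage in $Y \times \{t\}$ is called the vertical annulus at level $t$.

  \begin{proposition} \label{prop:forms}
    Suppose that a finite list of seams is given, repetitions being allowed.
    There exist symplectic forms $\omega_0,\dots,\omega_4$ on $X_0$, inducing its orientation, that satisfy the following:
    \begin{enumerate}
      \item on each $N_c(2)$, they are $T^2$-invariant and restrict to the same area form on the torus fibres;
      \item on each $N_c(1/2)$, they are all equal to the same product form;
      \item $u_i(Y)\,\omega_i$ is positive on $\xi$ along each truncated face $Y$;
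      \item the vertical annuli over the given seams, taken at suitable distinct levels, are Lagrangian for every $\omega_i$.
    \end{enumerate}
  \end{proposition}

  \begin{proof}
    We apply Thurston's argument \cite{Thu} twice, first along the faces and then along the corners.
    The forms will be
    \[
      \omega_i := d\lambda_i + \varepsilon\eta + C_1\zeta_i + C_2\nu.
    \]
    Below, ``invariant'' means $T^2$-invariant near the blocks $N_c(2)$.
    By averaging, a form with invariant exterior derivative can be made invariant by adding an exact form.

    \emph{The form $\lambda_i$.}
    Give $V_g^+$ the pull-back of $u(g(i),P)\,\Omega^+$, and give $V_g^-$ the pull-back of $\Omega_{g(i)}^-$.
    These forms are exact, since the lines span $H_2(S;\R)$; choose invariant primitives.
    Let $\lambda^\pm$ be the primitives on the two sides of a truncated face $Y$, and let $\lambda^0$ be the pull-back of $\lambda^+|_Y$ to the collar.
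    By Lemma \ref{lem:forms} and (\ref{eq:sign}), the three forms $d\lambda^\pm$ and $d\lambda^0$ have the sign $u_i(Y)$ on $\xi$ at $t = 0$.
    We fix $\delta$ so small that this remains true on the collars, for every $i$.

    Patch the three primitives by a partition of unity in the variable $t$, independent of $i$, so as to get $\lambda^0$ near $t = 0$ and $\lambda^\pm$ for $\pm t \ge \delta/2$.
    This defines $\lambda_i$ on $X_0^\circ$.
    As $dt$ vanishes on $\xi$, the form $d\lambda_i$ has the sign $u_i(Y)$ on $\xi$ throughout each collar.
    Off the sets $\{|t| < \delta/2\}$, it is symplectic on $X_0^\circ$ and induces the given orientation.
    Extend $\lambda_i$ to an invariant form on $X_0$ that vanishes on each $N_c(1/2)$.
    We place the vertical annuli at distinct levels in the range where $\lambda_i = \lambda^0$.
    There $d\lambda_i$ is pulled back from a line, so it vanishes on them.

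    \emph{The form $\eta$.}
    The corner torus over $D_A \cap D_B$ is non-zero in $H_2(V;\R)$.
    Indeed, take $j \in B$ and $k \in A$.
    In suitable affine coordinates on $\CP^1$, the maps $f_j$ and $f_k$ are invertible functions on $S \setminus D$ that vanish to orders $(1,0)$ and $(0,1)$ along $(D_A,D_B)$.
    Thus $d\arg f_j \wedge d\arg f_k$ has non-zero integral over the torus.

    Pulling back a generic class by the folding map $X_0 \to V$, we obtain a closed invariant $2$-form $\eta$ that restricts to an area form on every torus fibre of every block.
    We may assume that on each $N_c(1/2)$ it is pulled back from $T^2$.
    On a vertical annulus, $\eta$ has a primitive which, inside the blocks, is a function on $\Delta_c(2)$ times the angular form of the circle fibre.
    The annuli lie over disjoint arcs in the discs $\Delta_c(2)$, so these primitives extend to an invariant $1$-form on $X_0$ that vanishes on each $N_c(1/2)$.
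    Subtracting its exterior derivative, we arrange that $\eta$ vanishes on the annuli.

    \emph{The form $\zeta_i$.}
    Let $b(t)$ be a bump function of integral $1$ that is positive on $(-\delta,\delta)$ and zero elsewhere.
    On the collar of a face $Y$ of type $A$, set
    \[
      \zeta_i := n_i(Y)\, b(t)\,dt \wedge \alpha_A, \qquad
      n_i(Y) := \begin{cases} 3 & \text{if } u_i(Y) = 1, \\ -2 & \text{if } u_i(Y) = -1. \end{cases}
    \]
    Extended by zero, this is a closed form on $X_0^\circ$.

    On $N_c(2) \cap X_0^\circ$ we can write $\zeta_i = \beta_1 \wedge d\theta_1 + \beta_2 \wedge d\theta_2$, where $\theta_1,\theta_2$ are the coordinates of $T^2$ and $\beta_1,\beta_2$ are closed $1$-forms on an annulus.
    A loop around this annulus enters each of the five positive tiles through a face of type $A$, say, and leaves it through a face of type $B$.
    The periods of $\beta_1$ and $\beta_2$ are therefore the coefficients of $n(\alpha_A-\alpha_B)|_{T^2}$, where $n$ is the sum of the weights $n_i$ of these five tiles.
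    By (\ref{eq:g}), as $V_g^+$ runs through these tiles, $g(i)$ takes each value in $\Z_5$ once.
    Hence
    \[
      n = 2 \cdot 3 + 3 \cdot (-2) = 0.
    \]
    Thus $\beta_1$ and $\beta_2$ are exact.
    Cutting off their primitives, we extend $\zeta_i$ to a closed invariant form on $X_0$ that vanishes on the torus fibres and on each $N_c(1/2)$.

    \emph{The form $\nu$.}
    On $N_c(2)$, let $\nu$ be the pull-back of a $2$-form that is supported in the interior of $\Delta_c(2)$ and nowhere zero on $\Delta_c(1)$, chosen so that $\nu \wedge \eta \ge 0$.
    Set $\nu := 0$ elsewhere.

    \emph{Non-degeneracy.}
    Choose $\varepsilon > 0$ so small that each $\kappa_i := d\lambda_i + \varepsilon\eta$ has the sign $u_i(Y)$ on $\xi$ in the collars, and has positive square on $X_0^\circ$ off the sets $\{|t| < \delta/2\}$.
    On $X_0^\circ$ we have
    \[
      (\kappa_i + C_1\zeta_i)^2 = \kappa_i^2 + 2C_1\,\zeta_i \wedge \kappa_i.
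    \]
    Since $n_i(Y)u_i(Y) > 0$, the last term is non-negative, and it is positive where $|t| \le \delta/2$.
    So the sum is positive on $X_0^\circ$ for large $C_1$.
    The forms $d\lambda_i$ and $\zeta_i$ vanish on the torus fibres of the blocks; hence,
    \[
      \omega_i^2 = (\kappa_i + C_1\zeta_i)^2 + 2C_2\,\varepsilon\,\nu \wedge \eta,
    \]
    which is positive everywhere for large $C_2$.
    We use the same constants for all $i$.
    Properties (1) and (2) hold by construction.
    Properties (3) and (4) hold because $\zeta_i$ and $\nu$ vanish on the level sets of $t$ in the collars.
  \end{proof}

\subsection{The canonical classes}

  \begin{proposition} \label{prop:classes}
    The canonical classes $K_i$ of the forms $\omega_i$ satisfy
    \[
      K_i^2 = 480, \qquad (K_0+\dots+K_4)^2 = 0.
    \]
  \end{proposition}

  \begin{proof}
    Let $p \colon X_0 \to \widehat{X}$ collapse the circle fibres of the faces and the corner tori.
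    The space $\widehat{X}$ consists of copies $S_g^\pm$ of $S$ glued along their lines, and
    \[
      p_*[X_0] = \sum_{g \in G} \big( [S_g^+] - [S_g^-] \big).
    \]
    We claim that $K_i = p^*k_i$ for a class $k_i$ that has degree $u_i(Y)$ on the line $p(Y)$, for every face $Y$.

    As $p$ is a homeomorphism off the faces, it suffices to identify the restriction of the canonical bundle to their union with a pull-back.
    On each block $N_c(1)$, choose an invariant compatible almost complex structure and an invariant trivialisation of the canonical bundle.
    Along a truncated face $Y$, the tangent bundle is the sum of the symplectic plane field $\xi$ and its symplectic complement, and the latter is trivialised by $(dt,\alpha_A)$.
    The canonical bundle is therefore the pull-back of the cotangent bundle of the pair of pants, oriented by $u_i(Y)$.
    This identification can be taken $T^2$-invariant over the boundary tori.
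    So the bundle descends.
    On the line $p(Y)$ it is obtained by extending that cotangent bundle over three discs by means of rotation invariant trivialisations.
    A pair of pants has Euler characteristic $-1$, so the degree is $u_i(Y)$, as claimed.

    A class on $S$ is determined by its degrees on the lines.
    By (\ref{eq:Lj}) and (\ref{eq:sign}), the class $k_i$ restricts to $\pm L$ on $S_g^+$ and to $2F_{g(i)}-L$ on $S_g^-$.
    Thus $K_i^2 = 60 \cdot 5 + 60 \cdot 3 = 480$.
    The class $\sum_i k_i$ has degree $-1$ on every line, so it restricts to $-L$ on every $S_g^\pm$.
    Thus $(\sum_i K_i)^2 = 60 \cdot 5 - 60 \cdot 5 = 0$.
  \end{proof}

  Since $K_i^2 = 2\chi+3\tau$ and $\chi(X_0) = 240$, we also see that $\tau(X_0) = 0$ and $b_+(X_0) \ge 119$.

\section{Symplectic sums and the fundamental group}
  We now kill the fundamental group of $X_0$ while keeping all five forms.

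\subsection{Sums along tori}

  \begin{definition}
    A pentad is a closed, oriented, connected $4$-manifold $X$ with five symplectic forms inducing its orientation.
    Its defect is
    \[
      \mathfrak{d}(X) := c_1^2(X) - (K_0+\dots+K_4)^2,
    \]
    where the $K_i$ are the canonical classes.
    An embedded oriented torus of square zero is admissible if all five forms are positive on it.
  \end{definition}

  Thus $\mathfrak{d}(X_0) = 480$.
  We regard the elliptic surface $E(n)$ as a pentad with five equal forms.
  Its defect is zero, and a regular fibre is admissible and has simply connected complement.

  \begin{lemma} \label{lem:sum}
    Let $T \subset X$ and $T' \subset X'$ be admissible tori in pentads.
    Their fibre sum $X''$ is a pentad, and $c_1^2$, $\tau$, and $\mathfrak{d}$ are additive.
    Any given finite set of admissible tori disjoint from $T$ and $T'$ remains admissible.
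  \end{lemma}

  \begin{proof}
    Fix an orientation-preserving identification of the tori and trivialisations of their normal bundles.
    For each $i$, rescale the $i$-th form on $X'$ so that the areas agree, and apply Gompf's construction \cite[Theorem 1.4]{Gom} in small neighbourhoods of the tori.
    This gives five forms on the same smooth manifold.

    The $i$-th canonical class of $X''$ is the pull-back, under the collapsing map $X'' \to X \cup_{T=T'} X'$, of a class that restricts to $K_i+[T]$ and $K_i'+[T']$; see \cite[Lemma 2.4]{IP}.
    By adjunction, $K_i \cdot T = 0$ and $K_i' \cdot T' = 0$.
    Hence all the products $K_i \cdot K_j$ are additive.
    The signature is additive by Novikov's theorem.
  \end{proof}

  We will use two more facts about these sums.
  If $X' \setminus T'$ is simply connected, then, by van Kampen's theorem, $\pi_1(X'')$ is the quotient of $\pi_1(X)$ by the normal closure of $\pi_1(T)$.
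  By Usher's theorem \cite{Ush}, $X''$ is minimal provided that neither summand is an $S^2$-bundle and neither $X \setminus T$ nor $X' \setminus T'$ contains a symplectic sphere of square $-1$.
  The complement of a fibre in $E(n)$ contains no such sphere.
  Recall also that, when $b_+ \ge 2$, minimality depends only on the oriented smooth manifold \cite{T96}.

\subsection{A simply connected pentad}
  The tori in the following proof are made symplectic by winding them around symplectic fibres, like the braided tori of Fintushel and Stern \cite{FS}.
  Killing loops by sums with $E(1)$ is Gompf's method \cite{Gom}.

  \begin{proposition} \label{prop:Z}
    There exists a simply connected minimal pentad $Z$ with
    \[
      b_+(Z) \ge 2, \qquad c_1^2(Z) = \mathfrak{d}(Z) = 480, \qquad \tau(Z) = -8n_0
    \]
    for some integer $n_0 > 0$.
    It contains an admissible torus with simply connected complement.
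  \end{proposition}

  \begin{proof}
    Let $H \subset \pi_1(X_0)$ be the normal subgroup generated by the corner tori.
    As $S$ is simply connected, $\pi_1(V)$ is normally generated by meridians of the lines, so $H$ contains every loop that lies in a single tile.
    Every loop in $X_0$ is homotopic to a chain of paths, each of which lies in one tile and has its ends on corner tori.
    Any two corners of a tile are joined by a chain of its faces.
    Hence $\pi_1(X_0)/H$ is generated by finitely many loops $\ell$, each of which consists alternately of lifts of seams and of paths in blocks.
    The choice of the lifts and of the paths does not matter modulo $H$.
    We apply Proposition \ref{prop:forms} to the list of all these seams, and get one vertical annulus for each occurrence of a seam.
    We orient the circle fibres of the annuli by the circle action.

    We first modify the blocks.
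    In each $N_c(1/2)$, take the sum with a copy of $E(1)$ along a torus fibre, once for each end of an annulus on $\partial N_c(1)$ and once more.
    The five forms are the same product form there, so we can do this fibrewise and in the same way for all of them.
    Call the result $X_1$.
    Each block has become a simply connected elliptic Lefschetz fibration over a disc, whose regular fibres are admissible, and $\pi_1(X_1) = \pi_1(X_0)/H$.

    Each inserted piece lies over a small disc.
    It has monodromy factorisation $(ab)^6$, where $a$ and $b$ are the Dehn twists about the two coordinate circles of $T^2$; see \cite[Chapter 8]{GS}.
    The products of the first $0$, $3$, $6$, and $9$ factors are the four powers of the quarter turn $aba$.
    A suitable embedded arc across the small disc therefore transports any given oriented coordinate circle to the positively oriented $\theta_1$-circle.

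    We next connect the annuli.
    Each end of an annulus lies over an arc from $\partial\Delta_c(2)$ to $\partial\Delta_c(1)$.
    Prolong these arcs disjointly, each across its own small disc, into a central disc over which the fibration is still the product.
    We choose them so that every circle fibre arrives as the positively oriented $\theta_1$-circle.
    In the central disc, join the arcs in pairs as prescribed by the loops $\ell$, allowing transverse double points.

    Consider one of the resulting paths, with parameter $s \in [0,1]$ running in the direction of $\ell$.
    Trivialise the torus bundle over it by coordinates $(x,y)$ that are linear outside the small discs, so that the oriented $x$-circles are the circle fibres of the annuli at both ends.
    We choose the sign of $y$ so that $\omega_i(\partial_x,\partial_y) > 0$.
    On the annulus $\{y = h(s)\}$, the form $\omega_i$ takes the value
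    \[
      \omega_i(\partial_x,\partial_s) + h'(s)\,\omega_i(\partial_x,\partial_y).
    \]
    The first term is bounded, and it vanishes near $s = 0$ and $s = 1$ by Proposition \ref{prop:forms} (1) and (4).
    Take $h$ non-decreasing and constant near the ends, with end values modulo $2\pi$ that match the vertical annuli, and with $h'$ large where the first term is non-zero.
    Then all five forms are non-negative on this annulus, and positive somewhere.
    Over a double point in the central disc, we see two parallel $\theta_1$-circles, which are disjoint for a generic choice of the functions $h$.

    Together with the parts of the vertical annuli outside the blocks $N_c(2)$, these annuli form disjoint embedded tori $T_\ell$.
    The torus $T_\ell$ contains a loop that represents the conjugacy class of $\ell$ in $\pi_1(X_1)$.
    Its circle fibres are the orbits of a free circle action on a neighbourhood, so $T_\ell^2 = 0$.

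    Choose a $1$-form $\beta$ on $T_\ell$ with $\omega_i|_{T_\ell} + d\beta > 0$, and extend it with support near $T_\ell$.
    Since $\omega_i|_{T_\ell} \ge 0$, the form $\omega_i + \varepsilon'd\beta$ is symplectic and positive on $T_\ell$ for small $\varepsilon' > 0$.
    So we may assume that all the $T_\ell$ are admissible; the canonical classes are unchanged.

    Finally, choose a fibre $T$ over a point of a central disc that is away from all the paths.
    Over a small circle around this point, parametrised by $s \in \R/2\pi\Z$, take the torus $T_* = \{\theta_2 = s\}$.
    It is admissible for one of its orientations.
    As $\pi_1(T^2)$ dies in $X_1 \setminus T$, the torus $T_*$ contains a loop that is homotopic there to a meridian of $T$.

    Let $Z$ be the sum of $X_1$ with a copy of $E(1)$ along $T_*$ and along each $T_\ell$.
    Then $Z \setminus T$ and $Z$ are simply connected.
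    By Lemma \ref{lem:spin} and Usher's theorem, $Z$ is minimal.
    The numerical assertions follow from Proposition \ref{prop:classes} and Lemma \ref{lem:sum}, where $n_0$ is the total number of copies of $E(1)$.
  \end{proof}

\section{Estimates of the Yamabe invariant}

  \begin{proof}[Proof of Theorem \ref{thm:one}]
    By Taubes' theorem and Proposition \ref{prop:estimate}, every pentad $X$ with $b_+(X) \ge 2$ and $c_1^2(X) > 0$ has $\yinv(X) < 0$ and
    \begin{equation} \label{eq:excess}
      e(X) := \frac{\yinv(X)^2}{32\pi^2} - c_1^2(X) \ge \frac{\mathfrak{d}(X)}{200}.
    \end{equation}
    For the pentad $Z$ of Proposition \ref{prop:Z}, the right-hand side is greater than $2$.
  \end{proof}

  Theorem \ref{thm:many} also requires an upper bound for $e(X)$.
  We will obtain one from the formula
  \begin{equation} \label{eq:Is}
    \yinv(X)^2 = \inf_g \int_X s_g^2\,\dv_g,
  \end{equation}
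  which holds whenever $\yinv(X) \le 0$ \cite{L99}.
  The next lemma is a version with boundary of LeBrun's collapsing construction \cite{L99}.

  \begin{lemma} \label{lem:En}
    There is a constant $B_0$ with the following property.
    For every $n \ge 1$, the exterior of a regular fibre in $E(n)$ has a metric with $\int s^2\,\dv \le B_0$ which, near the boundary, is a fixed flat product metric on $T^2 \times S^1 \times [0,1]$, where $T^2$ is the fibre.
  \end{lemma}

  \begin{proof}
    The surface $E(n)$ is the minimal resolution of $(T^2 \times \Sigma)/\Z_2$, where the involution acts by $-1$ on $T^2$ and with $2n$ fixed points on a surface $\Sigma$ of genus $n-1$.
    Remove from $\Sigma$ two discs that are exchanged by the involution.
    Give the rest an invariant metric that is flat near the fixed points and cylindrical of circumference $1$ near the boundary.
    Fix a flat metric $g_T$ on $T^2$.
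    For the product with $\varepsilon^2g_T$, the integral of $s^2$ tends to zero with $\varepsilon$.
    Resolving the double points by sufficiently small Eguchi-Hanson metrics changes this integral by as little as we please \cite{L96,L99}.

    Now attach a collar with the metric $e^{2\phi(x)}g_T + dy^2 + dx^2$.
    Here $\phi$ increases from $\log\varepsilon$ to $0$, is constant near the ends, has slope $1$ outside two intervals of bounded length, and has uniformly bounded first and second derivatives.
    The scalar curvature and the volume of this collar are bounded independently of $\varepsilon$.
  \end{proof}

  \begin{proposition} \label{prop:family}
    There is a constant $B$ with the following property.
    Let $g,h \ge 3$, $n \ge 1$, and $0 \le k < (g-2)(h-2)$.
    Then there exists a simply connected minimal symplectic $4$-manifold $X$ with $\yinv(X) < 0$ and
    \begin{gather*}
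      c_1^2(X) = 8(g-1)(h-1) + 480k, \qquad \tau(X) = -8(2g+2h-4+n_0k+n), \\
      2k \le e(X) \le B(g+h+k).
    \end{gather*}
  \end{proposition}

  \begin{proof}
    Fix a hyperbolic one-holed torus $U$ with geodesic boundary, and two simple closed curves in its interior that meet once transversely.
    Choose a closed hyperbolic surface $\Sigma_g$ of genus $g$ that contains $g$ disjoint copies of $U$, and denote the curves in them by $a_p,b_p$.
    Choose $\Sigma_h$ with curves $c_q,d_q$ in the same way.
    Set
    \[
      T_{pq} := \begin{cases} a_p \times c_q & \text{if } p+q \text{ is even}, \\ b_p \times d_q & \text{if } p+q \text{ is odd}. \end{cases}
    \]
    These $gh$ tori lie in disjoint copies of $U \times U$.
    They are Lagrangian for the product K\"ahler form $\omega$, and linearly independent in homology.
    The $2g+2h-4$ tori with $\min(p,q) \le 2$ normally generate $\pi_1(\Sigma_g \times \Sigma_h)$.

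    Let $\eta$ be a closed form that restricts to an area form on every $T_{pq}$.
    For small $\varepsilon > 0$, make $\Sigma_g \times \Sigma_h$ a pentad by taking $\omega+\varepsilon\eta$ twice and $-\omega+\varepsilon\eta$ three times.
    All the $T_{pq}$ are admissible.
    The five canonical classes add up to minus the canonical class of $\omega$, so the defect is zero.

    Let $X$ be the sum of this pentad with a copy of $E(1)$ along each $T_{pq}$ with $\min(p,q) \le 2$, with a copy of $Z$ along each of $k$ other tori, and with $E(n)$ along one more.
    By Lemma \ref{lem:sum}, the facts recalled after it, and Proposition \ref{prop:Z}, $X$ is simply connected and minimal, has the stated $c_1^2$ and $\tau$, and has defect $480k$.
    These values give $b_+(X) \ge 2$, so the lower bound follows from (\ref{eq:excess}).

    The product metric on $\Sigma_g \times \Sigma_h$ has
    \[
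      \int s^2\,\dv = 32\pi^2 \cdot 8(g-1)(h-1) \le 32\pi^2c_1^2(X).
    \]
    We keep this metric outside the copies of $U \times U$ in which sums are taken.
    If we use the same gluing maps throughout, the sums with $E(1)$ and $Z$ have only four local models, and we fix an extension of the metric over each of them.
    For the sum with $E(n)$ we use Lemma \ref{lem:En}.
    Each sum thus increases $\int s^2\,\dv$ by at most a constant independent of $g$, $h$, $k$, and $n$.
    The upper bound now follows from (\ref{eq:Is}).
  \end{proof}

  \begin{proof}[Proof of Theorem \ref{thm:many}]
    Fix an integer $R > \max(2B,1)$, and let $g$ be a large even number.
    For $1 \le j \le m$, set
    \[
      h_j := g-60R^j, \quad k_j := (g-1)R^j, \quad n_j := (g-1)^2 - (2g+2h_j-4) - n_0k_j.
    \]
    For large $g$, these numbers satisfy the hypotheses of Proposition \ref{prop:family}.
    Let $M_j$ be the resulting manifold.
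    Then
    \[
      c_1^2(M_j) = 8(g-1)^2, \qquad \tau(M_j) = -8(g-1)^2
    \]
    for every $j$.
    As $g+h_j \le 3k_j$, we have $2k_j \le e(M_j) \le 4Bk_j$.
    Since $k_{j+1} > 2Bk_j$, it follows that
    \begin{equation} \label{eq:chain}
      0 < e(M_1) < \dots < e(M_m).
    \end{equation}

    Persson \cite[Theorem 3]{Per} proved that there is a constant $C$ such that, for all positive integers $x,y$ with $2x-6 \le y \le 8(x-Cx^{2/3})$, some simply connected minimal surface of general type has holomorphic Euler characteristic $x$ and $c_1^2 = y$.
    For large $g$, this applies to $x = 2(g-1)^2$ and $y = 4x$.
    It gives a surface $M$ with the same $c_1^2$ and $\tau$ as the $M_j$.

    Since $g$ is even, $\tau \equiv 8 \pmod{16}$, so all these manifolds have odd intersection forms by Rokhlin's theorem.
    The forms are indefinite and have the same rank and signature.
    By Freedman's theorem \cite{Fre}, the manifolds are homeomorphic.
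    Combining (\ref{eq:lebrun}) with (\ref{eq:chain}), we obtain the stated inequalities.
  \end{proof}

\end{document}
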